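\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,citecolor=cyan,linkcolor=purple]{hyperref}
\usepackage{tikz}
\usepackage[mathscr]{euscript}
\usepackage[margin=.89in]{geometry}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\A}{\mathscr{A}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\st}{\colon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\wt}{wt}

\title{Asphericity of arrangements is not combinatorial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

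\begin{abstract}
Much of the topology of an arrangement complement can be read from the
intersection poset. Falk and Randell asked whether this includes the property
of being a $K(\pi,1)$ space. We show that it does not: there are two
arrangements of planes in $\C^3$ with the same matroid, exactly one of which is
$K(\pi,1)$. The same pair gives two toric arrangements with the same matroid
scheme, exactly one of which has aspherical complement. The two arrangements
are Galois conjugate. It follows that asphericity of a smooth affine surface is
not preserved by conjugation, and that the group of a $K(\pi,1)$ arrangement
need not be good in the sense of Serre.
\end{abstract}

\maketitle

\section{Introduction}

The matroid of a complex hyperplane arrangement determines the cohomology ring
of its complement \cite{OS}. For toric and other abelian arrangements, the role
of the matroid is played by the poset of layers, or equivalently by the
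\textit{matroid scheme} of Bibby \cite{bibby}; see \cite{BR} for the
corresponding Orlik--Solomon algebra. These structures do not see everything.
The matroid does not determine the fundamental group \cite{rybnikov}, and the
poset of layers does not determine the integral cohomology ring \cite{pagaria}.

One of the oldest questions about an arrangement is whether it is $K(\pi,1)$,
meaning that its complement is aspherical. This holds for simplicial
\cite{deligne}, supersolvable \cite{terao} and reflection arrangements
\cite{bessis}, and for the families found in \cite{falk,GH}. Some other natural
combinatorial conditions were recently shown not to be sufficient \cite{restr}.
Falk and Randell asked whether the $K(\pi,1)$ property depends only on the
matroid (see \cite[\S3]{FR2}).

In this paper, we answer their question in the negative. Let $N$ be a positive
integer, let $\zeta=e^{2\pi i/N}$, and let $\A_s$ be the arrangement of $3N$
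planes in $\C^3$ with defining polynomial
\[
\frac{uvw\,(u^N-v^N)(v^N-w^N)(w^N-u^N)}{(u-v)(v-w)(w-\zeta^su)}.
\]
Its matroid is a rank three Dowling geometry with three points deleted, and its
projectivized complement is also the complement of a toric arrangement. We
prove that:
\begin{enumerate}[$\bullet$]
\item for odd $N$, all $\A_s$ with $s$ prime to $N$ have the same matroid, and
the toric arrangements have the same matroid scheme
(Proposition~\ref{prop:conj});
\item $\A_2$ is not $K(\pi,1)$ (Proposition~\ref{prop:simple});
\item $\A_s$ is $K(\pi,1)$ whenever $s$ is at distance at least $10^8$ from
every multiple of $N$ (Theorem~\ref{thm:aspherical}).
\end{enumerate}
Thus asphericity is not combinatorial, for hyperplane or for toric arrangements
(Theorem~\ref{thm:main}). We also obtain a $K(\pi,1)$ arrangement whose group
is not good (Corollary~\ref{cor:good}); the question of whether arrangement
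groups are good is raised in \cite[Question 4.2]{suciu}.

The first two items are easy. The second is the \textit{simple triangle}
obstruction of \cite[Thm.~3.1]{FR1}: three lines which meet pairwise in double
points bound a chamber. In $\A_s$ the same three lines are present, but the
triangle they bound is large and is crossed by many other lines. We show that
it then no longer gives rise to an essential sphere.

Our proof is a curvature count on spherical diagrams, in the tradition of
Gersten and Stallings \cite{stallings} and Corson \cite{corson}. This method
was brought to arrangements by Falk's weight test \cite{falk}, which assigns a
fixed angle to each corner of each chamber. Here the angles depend on the
diagram. We cut the diagram along its folds and assign weights to the corners
of the pieces. Only a few shapes of piece can then be positively curved, and
these are ruled out by an additive constraint on the signs of the half turns
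that the sphere makes around the lines. Subarrangements of the full monomial
arrangement have previously been used to test whether freeness is
combinatorial \cite{MV}, and the use of conjugate varieties goes back to Serre
\cite{serre}.

\tableofcontents

\section{The arrangements}

Throughout, $N\geq3$ and $s\not\equiv0\pmod N$. We write $\norm{s}$ for the
distance from $s$ to the nearest multiple of $N$.

\begin{definition}
Let $\T_s$ be the toric arrangement in $(\C^\times)^3/\C^\times\cong(\C^\times)^2$
consisting of the curves
\[
u/v=\zeta^i\ \ (i\not\equiv0),\qquad v/w=\zeta^j\ \ (j\not\equiv0),\qquad
w/u=\zeta^k\ \ (k\not\equiv s),
\]
and let $U_s$ be its complement.
\end{definition}

The complement of $\A_s$ is $\C^\times\times U_s$, so $\A_s$ is $K(\pi,1)$ if
and only if $U_s$ is aspherical. As a smooth affine surface, $U_s$ has the
homotopy type of a $2$-complex.

\begin{proposition}\label{prop:conj}
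If $k$ is prime to $N$, then $\A_s$ and $\A_{ks}$ have isomorphic matroids, and
$\T_s$ and $\T_{ks}$ have isomorphic posets of layers and matroid schemes.
\end{proposition}
\begin{proof}
The automorphism $\zeta\mapsto\zeta^k$ of $\Q(\zeta)$ carries the linear forms
defining $\A_s$ to those defining $\A_{ks}$, and it preserves ranks. The layers
of $\T_s$ correspond to the flats of $\A_s$ which lie in no coordinate plane.
The poset of layers determines the matroid scheme by \cite{bibby}.
\end{proof}

We will study $U_s$ through a covering space. Let
$V=\{(x,y,z)\in\R^3\st x+y+z=0\}$. The lines $x=i$, $y=j$, $z=k$, for integers
$i,j,k$, divide $V$ into equilateral triangles, whose sides we declare to have
length one. We call this triangulation the \textbf{grid}.

\begin{definition}
Put $(a,b,c)=(0,0,s)$. A grid line is \textbf{omitted} if it has the form $x=i$
with $i\equiv a$, or $y=j$ with $j\equiv b$, or $z=k$ with $k\equiv c$ modulo
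$N$. Otherwise it is \textbf{kept}. A grid vertex is \textbf{triple},
\textbf{double} or \textbf{single} according to the number of kept lines
through it. The six triangles at a vertex are its \textbf{sectors}. Let $X$ be
the complement in $V\otimes\C$ of the complexified kept lines.
\end{definition}

Every vertex is of one of these three kinds because $a+b+c\not\equiv0$. Setting
$(u/v,v/w,w/u)=(e^{2\pi ix/N},e^{2\pi iy/N},e^{2\pi iz/N})$ defines a covering
map $X\to U_s$. Up to translating the grid, only the sum $a+b+c=s$ matters. We
are therefore free to translate, to permute the coordinates, and to negate all
three of them; none of this changes $\norm{s}$.

\begin{figure}[ht]
\begin{tikzpicture}[x={(1cm,0cm)},y={(.5cm,.866cm)}]
\clip (-3.2cm,-2.3cm) rectangle (1.2cm,1.2cm);
\fill[black!45] (-1,-1)--(0,-1)--(-1,0)--cycle;
\foreach \k in {-2,-1,1} \draw (-7,\k)--(7,\k);
\foreach \k in {-4,-3,-2,-1,1,2} \draw (\k,-4)--(\k,3);
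\foreach \k in {-4,-3,-1,0,1} \draw (\k+4,-4)--(\k-3,3);
\draw[dashed] (-7,0)--(7,0) (0,-4)--(0,3) (2,-4)--(-5,3);
\end{tikzpicture}
\hspace{2cm}
\begin{tikzpicture}[x={(1cm,0cm)},y={(.5cm,.866cm)}]
\clip (-2.2cm,-.6cm) rectangle (2.2cm,2.9cm);
\fill[black!45] (-1,1)--(0,1)--(-1,2)--cycle;
\fill[black!12] (-1,1)--(-1,2)--(-2,2)--cycle (0,1)--(0,2)--(-1,2)--cycle;
\foreach \k in {0,1,2,3} \draw (-7,\k)--(7,\k);
\foreach \k in {-4,-3,-2,-1,1,2} \draw (\k,-2)--(\k,5);
\foreach \k in {-2,-1,1,2,3,4} \draw (\k+2,-2)--(\k-5,5);
\draw[dashed] (0,-2)--(0,5) (2,-2)--(-5,5);
\end{tikzpicture}
\caption{Omitted lines are dashed. Left: a simple triangle for $s=2$. Right: a
tip (dark) and its flanks (light); see Definition~\ref{def:tip}.}
\label{fig:grid}
\end{figure}

\begin{proposition}\label{prop:simple}
The group $\pi_1(U_2)$ retracts onto a subgroup isomorphic to $\Z^3$. In
particular, $U_2$ is not aspherical.
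\end{proposition}
\begin{proof}
The kept lines $x=-1$, $y=-1$, $z=1$ bound a grid triangle whose three vertices
are double (see Figure~\ref{fig:grid}). The meridians of these lines based in
that triangle commute pairwise. Their images in $H_1(U_2;\Z)$ are the classes
of meridians of three distinct planes of $\A_2$, which are part of a basis.
This gives the retraction. The fundamental group of an aspherical $2$-complex
cannot contain $\Z^3$.
\end{proof}

\section{Spherical diagrams}

In this section, we turn an essential sphere in $X$ into a combinatorial
object.

For a cell $\tau$ of the grid, let $X_\tau$ be the set of points of $X$ whose
real part lies in the open star of $\tau$. This star is convex and meets only
the grid lines containing $\tau$. Hence the inclusion of $X_\tau$ into the
complement of the complexified kept lines containing $\tau$ is a homotopy
equivalence. It follows that $X_\tau$ is aspherical, and that $\pi_1(X_\tau)$
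injects into $\pi_1(X)$. If $\tau$ is a triangle, or an edge on an omitted
line, then $X_\tau$ is contractible.

Let $e$ be an edge on a kept line $f=0$, where $f$ is $x-i$, $y-j$ or $z-k$.
Then $f$ is a homotopy equivalence $X_e\to\C^\times$. Consider a path in $X_e$
whose endpoints are barycenters of triangles adjacent to $e$. Given its
endpoints, its homotopy class is determined by its \textbf{label}, the total
change of $\arg f$ divided by $\pi$. The label is odd if the two triangles
differ and even if they agree.

\begin{definition}
Consider a cell decomposition of the sphere $S^2$ into triangles, with a
cellular map to $V$ that takes each triangle isomorphically onto a grid
triangle. An edge is a \textbf{fold} if the triangles on its two sides have the
same image, and a \textbf{pass} otherwise. Suppose that to each edge, with
image $e$, we assign a homotopy class of paths in $X_e$ joining the barycenters
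of the images of these two triangles. These data form a \textbf{diagram} if:
\begin{enumerate}
\item[(\textbf{D1})] every fold lies over a kept line and has nonzero label.
\item[(\textbf{D2})] for every vertex, with image $p$, the loop obtained by
concatenating the paths met while circling the vertex is null-homotopic in
$X_p$.
\end{enumerate}
A vertex of a diagram is called triple, double or single if its image is.
\end{definition}

\begin{proposition}\label{prop:diagram}
If $X$ is not aspherical, then a diagram exists.
\end{proposition}
\begin{proof}
The open sets $X_p$, for $p$ a grid vertex, cover $X$, and their nonempty
intersections are the $X_\tau$. So $X$ is homotopy equivalent to the homotopy
colimit of the $X_\tau$. This is a space $X'$ obtained as follows. Let $Y$ be
the graph of spaces over the $1$-skeleton of the grid with vertex spaces $X_p$
and edge spaces $X_e$. Attach to $Y$ one $2$-cell for each grid triangle, along
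the loop traced by its barycenter in the three cylinders $X_e\times[0,1]$. The
space $Y$ is aspherical, since its vertex and edge spaces are aspherical and
its edge groups inject.

As $X$ has the homotopy type of a $2$-complex, there is an essential map
$S^2\to X'$. We may assume that finitely many disjoint discs map
homeomorphically onto the new $2$-cells and that the rest of the sphere maps to
$Y$. Choose the map so that the number of discs is minimal. This number is
positive because $Y$ is aspherical. Make the map transverse to the slices
$X_e\times\{\frac12\}$. Their preimage consists of circles and arcs, and three
arcs end on each disc. Let $\Pi$ be a component of the union of the discs and
arcs.

The cell decomposition of $S^2$ dual to $\Pi$ has a triangle for each disc, an
edge for each arc, and a vertex for each component of $S^2\setminus\Pi$. It
maps to the grid, and each arc provides a path in the corresponding $X_e$. The
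loop in (D2) is the boundary of a component of $S^2\setminus\Pi$, which is a
disc. So it is null-homotopic in $X'$, and hence in $X_p$. If (D1) failed, some
arc would join two discs mapping to the same $2$-cell with opposite
orientations, along a null-homotopic path. These two discs could be cancelled
by a homotopy, contradicting minimality.
\end{proof}

\section{Corners and signs}

From now on we fix a diagram, with the aim of reaching a contradiction when
$\norm{s}$ is large. The map $S^2\to V$ changes orientation exactly along the
folds. There is at least one fold, since otherwise this map would be open.

\begin{definition}
Cutting $S^2$ along all folds produces compact connected surfaces with
boundary, called \textbf{regions}. A \textbf{corner} of a region is a vertex on
its boundary, and the \textbf{span} of the corner is the number of triangles of
the region at that boundary vertex. A corner of span $1$, $2$ or $3$ is
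\textbf{acute}, \textbf{obtuse} or \textbf{straight}, respectively. A vertex of
the diagram is a \textbf{crease} if it has exactly two corners and both are
straight.
\end{definition}

The number of corners at a vertex of the diagram is even. A corner of span $k$
sweeps through $k$ consecutive sectors. The next corner starts in the sector
where this one ended, and sweeps in the opposite direction. Thus the corners at
a vertex trace a closed walk on the hexagon of sectors, in which a corner of
span $k$ makes $k-1$ steps. At a single vertex, all spans are multiples of $3$.

\begin{definition}
The \textbf{sign} of a pass over a kept line $f=0$ is the sign of its label,
when it is crossed in the direction of increasing $f$.
\end{definition}

The last two parts of the next lemma come from the six-syllable relations in
the braid group on three strands, which are well known (see for instance
\cite{BM}).

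\begin{lemma}\label{lem:local}
Let $q$ be a vertex of the diagram.
\begin{enumerate}
\item For each kept line, the labels of the edges at $q$ over that line, read
while circling $q$, sum to zero. In particular, no fold at $q$ is the only edge
at $q$ over its line.
\item If $q$ is triple, then the triangles at $q$ do not all lie over one
sector.
\item Suppose that $q$ lies in six triangles and on no fold. Then the two edges
at $q$ over any kept line have the same sign. If $q$ is triple, the three
resulting signs are not all equal.
\item If $q$ is a triple crease, then the two passes inside either corner at
$q$ have opposite signs.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (1) is twice the winding number of $f$ along the loop in (D2), so it
vanishes. This also gives the first claim of (3), since the two edges are
crossed in opposite directions.

Now let $q$ be triple. The three lines form a reflection arrangement of type
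$A_2$. Dividing by the reflection group, (D2) becomes a relation
$\alpha^{k_1}\beta^{k_2}\alpha^{k_3}\cdots=1$ in the braid group
$\langle\alpha,\beta\mid\alpha\beta\alpha=\beta\alpha\beta\rangle$, where the
$k_i$ are the labels around $q$. We use the representation
\[
\alpha\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\beta\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
The images of $\alpha^2$ and $\beta^2$ generate a free group of rank two, which
proves (2).

In the situation of (3), the relation is
$\alpha^k\beta^l\alpha^m=\beta^m\alpha^l\beta^k$ by (1). Comparing upper right
entries gives $l(1+km)=k+m$. So if $k$ and $m$ have the same sign, then $l$ has
that sign too. Since $x+y+z=0$, consecutive rays at a grid vertex are crossed
alternately in the increasing and the decreasing direction. Hence the three
signs cannot be equal.

In the situation of (4), the relation is
$\alpha^k\beta^l\alpha^m\beta^{-k}\alpha^{-m}\beta^{-l}=1$ by (1), where
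$k\neq0$ is the label of a fold. So $\beta^l\alpha^m$ carries the fixed line of
$\beta$ to the fixed line of $\alpha$. It sends $(0,1)$ to $(m,1-lm)$, and
therefore $l=m=\pm1$. The two passes are crossed in opposite directions, so
their signs are opposite.
\end{proof}

\section{Weights}

For the remainder of the proof, assume that $\norm{s}\geq10^8$. In particular,
omitted lines of all three directions never come close to a common point. Near
a crossing of two omitted lines there are two triangles which need special
care.

\begin{definition}\label{def:tip}
A \textbf{tip} is a grid triangle whose sides lie on kept lines and which has
two double vertices. Its third vertex, which is triple, is an \textbf{apex}.
The two sectors at an apex which are adjacent to the tip are its
\textbf{flanks}. A region is a \textbf{sliver} if it consists of one triangle,
lying over a tip.
\end{definition}

Explicitly, suppose that $y=0$ and $z=0$ are omitted. Then there is a tip with
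vertices $(1,-1,0)$, $(1,0,-1)$ and apex $(2,-1,-1)$; see
Figure~\ref{fig:grid}. Every tip has this form after a symmetry. The flanks are
bounded by the ray pairs $\{(-1,0,1),(0,-1,1)\}$ and $\{(-1,1,0),(0,1,-1)\}$ at
the apex. When we say that a corner lies over a flank, or covers a flank, it is
understood that the corner is at a vertex over the apex.

\begin{definition}\label{def:wt}
The \textbf{weight} $\wt(\kappa)$ of a corner $\kappa$ is given by the
following table.
\begin{center}
\begin{tabular}{c|c|l}
span & weight & condition\\ \hline
$1$ & $0$ & $\kappa$ is the corner of a sliver at its triple vertex\\
 & $2$ & $\kappa$ is at a double vertex, or lies over a flank\\
 & $1$ & otherwise\\ \hline
$2$ & $2$ & \\ \hline
$3$ & $2$ & $\kappa$ is at a double vertex which is not a crease\\
 & $3$ & $\kappa$ is at a triple vertex which is not a crease, and covers no flank\\
 & $4$ & otherwise\\ \hline
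$4,5,6$ & $4$ & \\ \hline
$7$ & $6$ & $\kappa$ is at a double vertex\\
 & $8$ & $\kappa$ is at a triple vertex, and the corners next to it belong to slivers\\
 & $7$ & otherwise\\ \hline
$\geq8$ & $8$ &
\end{tabular}
\end{center}
An acute corner of weight $2$ is \textbf{heavy}, and a straight corner of
weight $3$ is \textbf{bent}.
\end{definition}

Weights should be read as angles, in units of $\pi/4$. We record two properties
which are immediate from the definition.
\begin{enumerate}
\item[(\textbf{W1})] Two acute corners at a triple vertex which lie over
adjacent sectors have total weight at least $2$.
\item[(\textbf{W2})] If a heavy corner has its sides on an $x$-line and a
$y$-line, then the $z$-coordinate of its vertex is congruent to $c-1$, $c$ or
$c+1$ modulo $N$. The same holds with the coordinates permuted.
\end{enumerate}

\begin{proposition}\label{prop:vertex}
At any vertex $q$ lying on a fold, the weights of the corners sum to at least
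$8$.
\end{proposition}
\begin{proof}
This is clear if some corner has span at least $8$. A corner of span $7$ either
has weight $8$, or has weight $7$ and a neighbor of positive weight, or has
weight $6$ and is at a double vertex, where all weights are at least $2$. So we
may assume that all spans are at most $6$.

If $q$ has exactly two corners, their spans are equal because the walk is
closed. The common span is not $1$ or $2$, by Lemma~\ref{lem:local}(1). Both
weights are then $4$. So assume that $q$ has at least four corners. We may also
assume that $q$ is triple, since otherwise every weight is at least $2$.

Suppose first that $q$ has both a corner of weight $0$ and a bent corner. Then
$q$ lies over an apex, and every bent corner covers the three sectors other
than the tip and its flanks. Start at the corner of weight $0$ and circle $q$
in either direction until the first bent corner. The corners in between make at
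least two steps, so they include two obtuse corners or a corner of weight $4$.
The two directions together contribute at least $8$.

In the remaining case, either every corner at $q$ has weight at least $1$, or
every corner of span at least $3$ has weight $4$. We distinguish cases by the
number of corners of span at least $3$.

\textit{At least two.} The total is at least $3+3+1+1$ or $4+4$.

\textit{Exactly one, of span $k$.} If $k\leq5$, at least two obtuse corners are
needed to close the walk, and the total is at least $3+2+2+1$ or $4+2+2$. If
$k=6$, at least one obtuse corner is needed, and we are done if there are two.
If there is only one, it crosses the ray $\rho$ which bounds the corner of span
$6$ on both sides. Its own sides are not over $\rho$, so there are acute
corners over both sectors adjacent to $\rho$. By (W1) the total is at least
$4+2+2$.

\textit{None.} The number of obtuse corners is even, and it is positive by
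Lemma~\ref{lem:local}(2). We are done if it is at least four. If it is two,
both obtuse corners cross the same ray $\rho$, and the walk stays in the two
sectors adjacent to $\rho$. In each of these sectors, the acute corners lead
from the wall other than $\rho$ back to that wall, so their number is even. It
is not zero, as otherwise the fold over that wall would be the only edge at $q$
over its line. By (W1) the total is at least $2+2+2\cdot2$.
\end{proof}

\section{Sum-closed colorings}

The signs inside a large triangular region will produce a $2$-coloring of an
interval in which both colors are closed under addition, apart from a sparse
set of exceptions. Here we show that such a coloring is eventually constant.
Put
\[
e=16,\qquad K=4e(e+1)=1088,\qquad L=3\cdot10^7.
\]
Then $(e+1)K^2<L$ and $3L<\norm{s}<N$.

\begin{lemma}\label{lem:color}
Let $m\geq L$, and let $E\subseteq\Z$ contain at most $e$ of any $N$
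consecutive integers. Let $t:\{1,\dots,m-1\}\setminus E\to\{\pm1\}$ be a
function such that
\begin{equation}\label{eq:sum}
t(i)=t(j)\implies t(i+j)=t(i)
\end{equation}
whenever $i$, $j$ and $i+j$ are in its domain. Then $t$ is constant on the
elements of its domain which exceed $K$.
\end{lemma}
\begin{proof}
Call $d\in\{1,\dots,K\}$ \textit{clean} if none of $d,2d,\dots,(e+1)d$ lies in
$E$. At most $e(e+1)$ of these integers are not clean.

Let $d$ be clean. We claim that $t(kd)=t(d)$ whenever $kd$ is in the domain.
For $k\leq e+1$ this follows from \eqref{eq:sum} by induction. For larger $k$,
choose $1\leq j\leq e+1$ with $(k-j)d\notin E$, and apply \eqref{eq:sum} to
$jd$ and $(k-j)d$. Any two clean integers $d,d'$ have a common multiple in the
domain, namely one of $dd',2dd',\dots,(e+1)dd'$. So $t$ takes a single value
$\varepsilon$ on the clean integers.

Now let $i>K$ be in the domain. If $i\leq3K/2$, there are more than
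$K/2=2e(e+1)$ ways to write $i=d+d'$ with $1\leq d,d'\leq K$. In one of them
both summands are clean, so $t(i)=\varepsilon$. If $i>3K/2$, there are more
than $e$ clean integers $d\leq K/2$, so one of them has $i-d\notin E$. Since
$i-d>K$, induction gives $t(i-d)=\varepsilon$, and hence $t(i)=\varepsilon$.
\end{proof}

\section{Curvature of regions}

\begin{proposition}\label{prop:region}
Every region $R$ satisfies $\sum_\kappa(4-\wt(\kappa))\geq8\chi(R)$, where the
sum is over the corners of $R$.
\end{proposition}
\begin{proof}
We proceed in five steps.

\medskip\noindent\textit{Step 1: the shape of a counterexample.}
Make each triangle of $R$ equilateral. Every interior vertex has angle a
positive multiple of $2\pi$, so the Gauss--Bonnet formula gives
\[
\sum_\kappa\bigl(3-\operatorname{span}(\kappa)\bigr)=6\chi(R)+6n,
\]
where $n\geq0$, and $n=0$ exactly when all interior angles are $2\pi$. Let $g$
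be the number of corners of span at most $2$, and $r$ the number of span at
least $7$. It follows that $2g-4r\geq6\chi(R)$. Equality forces $n=0$ and
forces all spans to be $1$, $3$ or $7$.

Define the \textit{surplus} of a corner to be $2-\wt(\kappa)$ if its span is at
most $2$, $4-\wt(\kappa)$ if its span is between $3$ and $6$, and
$8-\wt(\kappa)$ otherwise. It is nonnegative, and
\[
\sum_\kappa(4-\wt(\kappa))=2g-4r+(\text{total surplus}).
\]
So the proposition holds if $\chi(R)\leq0$. Suppose that it fails for $R$. Then
$R$ is a disc, $g=2r+3$, all interior angles are $2\pi$, all spans are $1$, $3$
or $7$, and the total surplus is at most $1$. By Definition~\ref{def:wt}, this
last condition means the following.
\begin{enumerate}[(i)]
\item $R$ is not a sliver. Every corner of $R$ at a double vertex is either
acute, or straight and at a crease.
\item $R$ has at most one corner which is acute but not heavy, or bent, or of
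span $7$ and weight $7$.
\end{enumerate}

\medskip\noindent\textit{Step 2: removing the corners of weight $8$.}
Let $\kappa$ be a corner of $R$ of span $7$ and weight $8$. It lies over the
apex $W$ of a tip $WPP'$. Its first and last triangles $\tau_1,\tau_7$ both lie
over this tip. Say that the side of $\kappa$ in $\tau_1$ lies over $WP$, so
that its side in $\tau_7$ lies over $WP'$.

Across the first of these sides is a sliver. So the endpoint over $P$ is not a
crease, and by (i) the corner of $R$ there is acute. Thus the edge of $\tau_1$
over $PP'$ is a fold. The corner of $R$ at the vertex of $\tau_1$ over $P'$
contains both $\tau_1$ and the second triangle $\tau_2$ of $\kappa$, so it is
straight. The same holds for $\tau_7$, with $P$ and $P'$ exchanged.

Delete $\tau_1$, and glue the freed edge of $\tau_2$ to the boundary edge of
$\tau_7$ over $WP'$. The result is again a flat disc mapping to the grid. The
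corner $\kappa$ has become an interior vertex, two acute corners have
disappeared, and the boundary now runs straight along $PP'$. Only vertices over
$W$, $P$ and $P'$ are affected.

Doing this for all such corners yields a flat disc $R^\circ$. By (ii), one of
the following holds.
\begin{enumerate}[(A)]
\item $R^\circ$ is an equilateral triangle, and at least two of its three acute
corners are heavy.
\item Apart from straight corners, $R^\circ$ has one corner of span $7$ and
five acute corners, all of them heavy.
\end{enumerate}

\medskip\noindent\textit{Step 3: signs in a triangle.}
Let $\Delta\subseteq R^\circ$ be an equilateral triangle of side $m$ made of
grid triangles, and suppose that the two sides through its vertex $C$ lie in
$\partial R^\circ$. Say that these sides are on an $x$-line and a $y$-line. For
$0<i<m$, let $x_i,y_i,z_i$ be the three grid lines crossing $\Delta$ whose
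coordinate differs by $i$ from that of $C$. Then $z_i$ meets $x_i$ on one side
through $C$ and meets $y_i$ on the other. The lines $x_i$ and $y_j$ meet on
$z_{i+j}$ if $i+j<m$, and on the third side if $i+j=m$.

Let $E$ be the set of $i$ such that one of $x_i,y_i,z_i$ is omitted or contains
an apex, or such that $z_i$ ends at a bent corner. In each direction, the lines
which are omitted or contain an apex form five residue classes modulo $N$. For
the $x$-lines these are $a$, $a\pm1$ and $-b-c\pm2$. There is at most one bent
corner, so $E$ contains at most $16$ of any $N$ consecutive integers.

Let $i\notin E$. The lines $x_i,y_i,z_i$ avoid the vertices affected in Step 2.
By Lemma~\ref{lem:local}(3), each of them has a constant sign $\sigma$ inside
$\Delta$. The two ends of $z_i$ are triple vertices, not over an apex, where
the corner is not bent. So they are creases, and Lemma~\ref{lem:local}(4)
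allows us to define
\[
t(i):=\sigma(x_i)=\sigma(y_i)=-\sigma(z_i).
\]
Lemma~\ref{lem:local}(3), applied at $x_i\cap y_j$, shows that $t$ satisfies
\eqref{eq:sum}. If $i,m-i\notin E$ and $x_i\cap y_{m-i}$ is a straight corner
of $R^\circ$ which is not bent, then Lemma~\ref{lem:local}(4) gives
\begin{equation}\label{eq:opposite}
t(i)=-t(m-i).
\end{equation}

We deduce the following claim.
\begin{enumerate}
\item[($*$)] The third side of $\Delta$ does not begin with a segment of length
at least $L$ contained in a side of $R^\circ$.
\end{enumerate}
Indeed, suppose that it does, so that $m\geq L$. Exchanging $x$ and $y$ if
necessary, the points $x_i\cap y_{m-i}$ with $0<i<L$ are straight corners of
$R^\circ$. At most $16+16+1$ of the integers $K<i\leq K+34$ have $i\in E$, or
$m-i\in E$, or a bent corner at this point. So \eqref{eq:opposite} holds for
one of them, contradicting Lemma~\ref{lem:color}.

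\medskip\noindent\textit{Step 4: case (A).}
By ($*$), the triangle $\Delta=R^\circ$ has side $m<L$. Let $C_1$ and $C_2$ be
heavy corners. We may assume that they share an $x$-line, and that their other
sides are on a $y$-line and a $z$-line, respectively. By (W2), we may translate
so that $y=0$ and $z=0$ are omitted, $|z(C_1)|\leq1$ and $|y(C_2)|\leq1$. All
coordinates on $\Delta$ then have absolute value at most $2m+2$. Since
$\norm{s}>3L$, no omitted $x$-line comes within distance one of $\Delta$, and
the only apexes it can contain are $\pm(2,-1,-1)$.

If $C_1$ lay over a flank, then up to sign $C_1=(2,-1,-1)$ and
$C_2=(2,-1-m,-1+m)$, contradicting $|y(C_2)|\leq1$. The same argument applies
to $C_2$. So both are double vertices, and up to sign the vertices of $\Delta$
are
\[
(m,-m,0),\qquad(m,0,-m),\qquad(2m,-m,-m).
\]
If $m=1$, then $R^\circ$ has no interior vertex, so $R=R^\circ$ is a sliver,
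contradicting (i).

Let $m\geq2$. Then $\Delta$ contains no tip, so nothing was done in Step 2, and
$R=\Delta$. Its third corner is not heavy, so by (ii) it has no bent corner.
All grid lines crossing $\Delta$ are kept. No corner of $\Delta$ covers a
flank, since the flanks at $(2,-1,-1)$ lie in the half-plane $x\leq2$ and
$\Delta$ lies in $x\geq m$. Hence every straight corner of $\Delta$ is at a
triple crease. The construction of Step 3 therefore defines $t(i)$ for all
$0<i<m$, satisfying \eqref{eq:sum} and \eqref{eq:opposite} without exceptions.
By \eqref{eq:sum} we get $t(i)=t(1)$ for all $i$, which contradicts
\eqref{eq:opposite}.

\medskip\noindent\textit{Step 5: case (B).}
Let $C_0,C_1,\dots,C_5$ be the non-straight corners in cyclic order, where
$C_0$ has span $7$. Extend the side $C_1C_0$ beyond $C_0$ until it meets the
boundary at a point $Q$. This cuts off a flat disc whose non-straight corners
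are $C_1,\dots,C_j$ for some $j$, and $Q$. The exterior angles of this disc sum
to $2\pi$. They are $2\pi/3$ at each $C_i$, and $\pi/3$ or $2\pi/3$ at $Q$. So
$j=2$, and the disc is an equilateral triangle $C_1C_2Q$. Applying ($*$) with
$C=C_2$ shows that the side $C_0C_1$ has length less than $L$. By symmetry, so
does $C_0C_5$.

The directions of the six sides repeat with period three. After permuting
coordinates, the sides $C_0C_1,C_1C_2,\dots,C_5C_0$ lie on lines
\[
y=y',\quad x=x',\quad z=z',\quad y=y'',\quad x=x'',\quad z=z''.
\]
By (W2), the following congruences modulo $N$ hold up to an error of at most
$1$:
\[
x'+y'\equiv-c,\quad x'+z'\equiv-b,\quad y''+z'\equiv-a,\quad
x''+y''\equiv-c,\quad x''+z''\equiv-b.
\]
The middle three give $x'+x''\equiv a-b-c$ up to an error of $3$. With the
outer two, we find that $x(C_0)=-y'-z''\equiv a$ up to an error of $5$. Both
$x'$ and $x''$ are within $L$ of $x(C_0)$. Hence $2a\equiv a-b-c$ up to an
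error of $2L+13$. This says that $\norm{s}\leq2L+13$, a contradiction.
\end{proof}

\section{Asphericity and its consequences}

\begin{theorem}\label{thm:aspherical}
If $\norm{s}\geq10^8$, then $U_s$ is aspherical, and so $\A_s$ is a $K(\pi,1)$
arrangement.
\end{theorem}
\begin{proof}
Otherwise the covering space $X$ is not aspherical, and
Proposition~\ref{prop:diagram} provides a diagram. Suppose that it has $n_1$
folds, with $n_0$ endpoints in all. Then $2=n_0-n_1+\sum_R\chi(R)$, and there
are $2n_1$ corners. Therefore
\[
16=\sum_{q}\Bigl(8-\sum_{\kappa\text{ at }q}\wt(\kappa)\Bigr)
+\sum_R\Bigl(8\chi(R)-\sum_{\kappa\text{ in }R}(4-\wt(\kappa))\Bigr),
\]
where $q$ ranges over the endpoints of folds and $R$ over the regions. No
summand on the right is positive, by Propositions~\ref{prop:vertex} and
\ref{prop:region}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $N>2\cdot10^8$ be odd, and let $s=(N+1)/2$.
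\begin{enumerate}
\item The hyperplane arrangements $\A_s$ and $\A_2$ have isomorphic matroids.
The first is $K(\pi,1)$ and the second is not.
\item The toric arrangements $\T_s$ and $\T_2$ have isomorphic posets of layers
and matroid schemes. The complement of the first is aspherical and the
complement of the second is not.
\item The smooth affine surfaces $U_s$ and $U_2$ are defined over $\Q(\zeta)$
and are Galois conjugate. The first is aspherical and the second is not.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $4s\equiv2\pmod N$ and $\norm{s}=(N-1)/2\geq10^8$. Now apply
Proposition~\ref{prop:conj} with $k=4$, Proposition~\ref{prop:simple} and
Theorem~\ref{thm:aspherical}.
\end{proof}

Recall that a group $G$ is \textbf{good} if the map to its profinite completion
$\widehat G$ induces an isomorphism on cohomology with coefficients in every
finite $G$-module.

\begin{corollary}\label{cor:good}
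For $N$ and $s$ as in Theorem~\ref{thm:main}, the group $G=\pi_1(U_s)$ has
cohomological dimension at most two, but $H^3(\widehat G;\F_p)\neq0$ for every
prime $p$. In particular, neither $G$ nor the group $G\times\Z$ of the
$K(\pi,1)$ arrangement $\A_s$ is good.
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{thm:aspherical}. Conjugate varieties
have isomorphic \'etale fundamental groups, so $\widehat G$ is isomorphic to
the profinite completion of $\pi_1(U_2)$. By Proposition~\ref{prop:simple}, it
retracts onto $\widehat\Z^3$. Hence $H^3(\widehat G;\F_p)\neq0$, while
$H^3(G;\F_p)=0$. Likewise $H^4(\widehat G\times\widehat\Z;\F_p)\neq0$, while
$H^4(G\times\Z;\F_p)=0$.
\end{proof}

\begin{remark}
When $N$ is a large prime, the $N-1$ arrangements $\A_s$ form one Galois orbit.
All but a bounded number of them are $K(\pi,1)$, yet $\A_2$ is not. The
constant $10^8$ comes from Lemma~\ref{lem:color} and is certainly far from
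optimal. We do not know the smallest number of planes in a counterexample.
Taking products with coordinate arrangements gives counterexamples in every
rank at least three.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bessis} D.~Bessis, \emph{Finite complex reflection arrangements are
$K(\pi,1)$}, Ann. of Math. (2) \textbf{181} (2015), 809--904.

\bibitem{bibby} C.~Bibby, \emph{Matroid schemes and geometric posets},
arXiv:2203.15094.

\bibitem{BR} C.~Bibby and P.~Ramsey, \emph{The Orlik--Solomon algebra of a
locally geometric poset and cohomology of complex abelian arrangements},
arXiv:2608.23384.

\bibitem{BM} T.~Brady and J.~McCammond, \emph{Three-generator Artin groups of
large type are biautomatic}, J. Pure Appl. Algebra \textbf{151} (2000), 1--9.

\bibitem{corson} J.~M. Corson, \emph{Complexes of groups}, Proc. London Math.
Soc. (3) \textbf{65} (1992), 199--224.

\bibitem{deligne} P.~Deligne, \emph{Les immeubles des groupes de tresses
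g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

\bibitem{falk} M.~Falk, \emph{$K(\pi,1)$ arrangements}, Topology \textbf{34}
(1995), 141--154.

\bibitem{FR1} M.~Falk and R.~Randell, \emph{On the homotopy theory of
arrangements}, Adv. Stud. Pure Math. \textbf{8} (1987), 101--124.

\bibitem{FR2} M.~Falk and R.~Randell, \emph{On the homotopy theory of
arrangements, II}, Adv. Stud. Pure Math. \textbf{27} (2000), 93--125.

\bibitem{GH} K.~Goldman and J.~Huang, \emph{A new class of affine $K(\pi,1)$
arrangements}, arXiv:2512.00318.

\bibitem{MV} S.~Marchesi and J.~Vall\`es, \emph{Triangular arrangements on the
projective plane}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem{restr} \emph{On restrictions of $K(\pi,1)$-arrangements}, preprint,
arXiv:2612.15027.

\bibitem{OS} P.~Orlik and L.~Solomon, \emph{Combinatorics and topology of
complements of hyperplanes}, Invent. Math. \textbf{56} (1980), 167--189.

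\bibitem{pagaria} R.~Pagaria, \emph{Two examples of toric arrangements},
J. Combin. Theory Ser. A \textbf{167} (2019), 389--402.

\bibitem{rybnikov} G.~L. Rybnikov, \emph{On the fundamental group of the
complement of a complex hyperplane arrangement}, Funct. Anal. Appl.
\textbf{45} (2011), 137--148.

\bibitem{serre} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives
conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris \textbf{258} (1964),
4194--4196.

\bibitem{stallings} J.~R. Stallings, \emph{Non-positively curved triangles of
groups}, in: Group theory from a geometrical viewpoint (Trieste, 1990), World
Scientific, 1991, 491--503.

\bibitem{suciu} A.~I. Suciu, \emph{Profinite completions and cohomology jump
loci}, arXiv:2609.38675.

\bibitem{terao} H.~Terao, \emph{Modular elements of lattices and topological
fibration}, Adv. Math. \textbf{62} (1986), 135--154.

\end{thebibliography}

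\end{document}
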